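\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\on}{\operatorname}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\ad}{\on{ad}}
\newcommand{\Ham}{\on{Ham}}
\newcommand{\U}{\on{U}}
\newcommand{\as}{\mathsf{a}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Coherence of the linearization functor]{Coherence of the
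linearization functor\\ and singular values of operator products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the linearization functor for moment maps in the sense
of Lu is an equivalence of tensor categories, provided that ordinary
Hamiltonian $K$-spaces are equipped with the classical
Knizhnik-Zamolodchikov associator. If $K$ is non-abelian there is no
tensor equivalence for the usual associator, and Lu's category is
coboundary but admits no braiding. This answers a question of
Alekseev, Meinrenken and Woodward. Our isomorphisms come from a
Fuchsian system, which we also use to prove the Thompson conjecture in
every unital real or complex $C^*$-algebra.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a compact connected Lie group with the Lu-Weinstein Poisson
structure \cite{LW}, and let $K^*$ be its Poisson dual. Ordinary
Hamiltonian $K$-spaces have moment maps in $\fk^*$, and those of Lu
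\cite{Lu} have moment maps in $K^*$. Both form tensor categories, and
Alekseev's linearization functor \cite{Al} identifies the underlying
categories. Alekseev, Meinrenken and Woodward \cite{AMW} proved that,
for compact symplectic spaces, the linearization of a product is
isomorphic to the product of the linearizations. They deduced the
Thompson conjecture for complex matrices, first proved by Klyachko
\cite{Kl}, and for real matrices. They also asked whether Lu's
category is braided.

The isomorphism of \cite{AMW} is a Moser flow, and so are its later
refinements. Alekseev-Meinrenken \cite{AM} obtained it from a
bisection over $\fk^*\times\fk^*$, which makes it natural and removes
the compactness assumption. Evens-Lu \cite{EL} adapted it to all real
semi-simple groups, where the Thompson conjecture is due to
Kapovich-Leeb-Millson \cite{KLM}. These results treat one product at a
time, and do not address compatibility with the associativity and
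commutativity of products.

Our first main result settles these compatibilities. We write down a
natural isomorphism, for arbitrary Hamiltonian Poisson manifolds, in
terms of the connection matrices of a Fuchsian system (Theorem
\ref{th:products}). Its failure to be associative is exactly the
classical Knizhnik-Zamolodchikov associator, that is, the regularized
holonomy of the Schlesinger equations (Theorem \ref{th:assoc}). It
follows that Lu's category is a coboundary category, and the commutor
has a closed formula (Theorem \ref{th:cob}). For non-abelian $K$ this
cannot be improved: Lu's category has no braiding, and no functor
whatever is a tensor equivalence onto the ordinary category with its
usual associator (Theorem \ref{th:nobraid}). Thus the answer to the
question of \cite{AMW} is negative.

Our second main result is that the Thompson conjecture holds in every
unital real or complex $C^*$-algebra (Theorem \ref{th:thompson},
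Corollary \ref{cor:thompson}). In particular, any two self-adjoint
elements satisfy
\begin{equation}\label{eq:ST}
e^{a/2}e^be^{a/2}=e^{uau^\dagger+vbv^\dagger}
\end{equation}
for unitaries $u,v\in C^*(1,a,b)$ depending real-analytically on
$(a,b)$. For matrices, the existence of $u,v$ was conjectured by
So-Thompson \cite{ST} and deduced from Klyachko's theorem in
\cite{So}. In infinite dimensions, Bercovici-Collins-Dykema-Li
\cite{BCDL} described the singular numbers of products in finite von
Neumann algebras. Antezana-Larotonda-Varela \cite{ALV} proved
approximate and dilated forms of the unitary analogue of
\eqref{eq:ST}, for compact operators and embeddable factors. For
elements of small norm, formulas of this type come from the
Kashiwara-Vergne series, see \cite{Ro}. Our statement is exact, and
needs neither a trace nor a bound on the norms.

Several ideas below have earlier sources. Alekseev-Malkin \cite{AMa}
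used connections with the same reality condition, on a sphere with
three holes, to identify the reduced spaces of triples of coadjoint
and of dressing orbits. Theorem \ref{th:products} is an unreduced and
universal form of their result. The Poisson property of monodromy maps
also appears in Hitchin \cite{Hi}, and Boalch \cite{Bo} linearized
$K^*$ itself by Stokes data. For formal power series, connection
matrices and classical limits of associators were studied in
\cite{AET,EH}. That the Schlesinger equations are a classical limit of
the Knizhnik-Zamolodchikov equations is due to Reshetikhin \cite{Re}.
Theorems \ref{th:assoc} and \ref{th:cob} are global classical
counterparts of results of Drinfeld \cite{Dr}. Finally, the relation
between Fuchsian systems and factorization of piecewise constant
matrix functions is classical, see \cite{ES}.

\section{Moment maps and linearization}
\label{sec:moment}

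In this Section we fix conventions, following \cite{AMW}, and state
the linearization theorem.

\subsection{The dual group}
Let $B$ be an invariant inner product on $\fk$, and write
$\fg=\fk^\C=\fk\oplus\fp$ with $\fp=i\fk$. We realize $G=K^\C$ as a
closed group of complex matrices whose unitary elements form $K$, and
denote adjoints by $\dagger$. The dual group is the factor $K^*=AN$ of
an Iwasawa decomposition $G=K^*K$. Put
$$\kappa(lk)=k,\qquad k^l=\kappa(kl),\qquad l\in K^*,\ k\in K.$$
The dressing action is the action of $K$ on $K^*=G/K$. The form
$\la\cdot,\cdot\ra=2\on{Im}B^\C$ vanishes on $\fk$, on $\fp$ and on
$\fa\oplus\fn$, and identifies each of the last two with $\fk^*$. We
regard ordinary moment maps as $\fp$-valued. The condition
$E(Z)K=e^ZK$ defines an equivariant diffeomorphism $E:\fp\to K^*$.

\subsection{Two tensor categories}
Write $\xi_M(m)=\frac{d}{dt}|_{t=0}\exp(-t\xi).m$ for $\xi\in\fk$. The
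objects $(M,\omega,\Phi)$ of $\Ham(\fk^*)$ and $(M,\Omega,\Psi)$ of
$\Ham(K^*)$ are symplectic $K$-manifolds with equivariant maps to
$\fp$ and $K^*$ respectively, such that
$$\iota(\xi_M)\omega=d\la\Phi,\xi\ra,\qquad
\iota(\xi_M)\Omega=\Psi^*\la\theta^R,\xi\ra.$$
Here $\theta^R$ is the right-invariant Maurer-Cartan form. We also
admit Poisson manifolds, on whose symplectic leaves these conditions
hold. All isomorphisms constructed below have the form
$(m_j)\mapsto(k_j(m).m_j)$, up to the order of the factors. They
preserve leaves, so it suffices to check formulas in the symplectic
case. As in \cite{AMW}, morphisms are equivariant Poisson isomorphisms
preserving the moment maps.

The product $\times$ in $\Ham(\fk^*)$ has the diagonal action and the
sum of the moment maps. The product $M_1\otimes\cdots\otimes M_n$ in
$\Ham(K^*)$ is the product manifold with 2-form $\sum\Omega_j$ and
moment map $\Psi_1\cdots\Psi_n$, where $k\in K$ acts on the $j$th
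factor by $k^{\Psi_1(m_1)\cdots\Psi_{j-1}(m_{j-1})}$. Both products are
associative under the usual identifications.

\subsection{Linearization}
There is a closed 2-form $\varpi$ on $\fp$, denoted $d\beta$ in
\cite[Section 3.1]{AMW}, whose pull-back to $\fa$ vanishes and which
satisfies
\begin{equation}\label{eq:varpi}
\iota(\xi_\fp)\varpi=E^*\la\theta^R,\xi\ra-d\la\cdot,\xi\ra,
\qquad \xi\in\fk.
\end{equation}
These properties determine $\varpi$. Indeed, the difference of two
such forms is closed and horizontal, hence invariant, and it vanishes
at the regular points of $\fa$.

\begin{theorem}[Linearization Theorem \cite{Al,AMW}]
The functor
$$(M,\omega,\Phi)\mapsto M^E=(M,\ \omega+\Phi^*\varpi,\ E\circ\Phi)$$
is an isomorphism of categories $\Ham(\fk^*)\to\Ham(K^*)$.
\end{theorem}

Its inverse is the linearization functor.

\section{Fuchsian systems with self-adjoint data}
\label{sec:fuchs}

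In this Section $\A$ is a unital complex $C^*$-algebra, with
self-adjoint part $\A_\sa$. We attach to each tuple of self-adjoint
elements a tuple of positive invertible elements, and show that this
correspondence is bijective.

\subsection{Connection matrices}
Fix real numbers $x_1>\cdots>x_n$. They cut $\R$ into open intervals
$I_0,\ldots,I_n$, numbered from right to left. Let $\HH$ be the closed
upper half plane with the $x_j$ removed. Given
$Z=(Z_1,\ldots,Z_n)\in\A_\sa^n$, put $Z_\infty=\sum_{j=1}^n Z_j$ and
$R_j=Z_j/\pi i$, and consider on $\HH$ the equation
\begin{equation}\label{eq:fuchs}
F'(z)=F(z)\sum_{j=1}^n\frac{R_j}{z-x_j}.
\end{equation}
We take $0\le\arg z\le\pi$. Then $z^{R_j}=|z|^{R_j}e^{Z_j\arg z/\pi}$,
where $|z|^{R_j}$ is unitary, so $z^{\pm R_j}$ is bounded.

\begin{lemma}\label{lem:frob}
There are a unique solution $F$ and unique invertible elements
$C_1,\ldots,C_n$ such that
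$$F(z)=z^{R_\infty}f_\infty(z)\ \text{ near }\infty,\qquad
F(z)=C_j(z-x_j)^{R_j}f_j(z)\ \text{ near }x_j,$$
with $f_\infty,f_j$ holomorphic and equal to $1$ at $\infty,x_j$
respectively. All these depend real-analytically on $Z$. On $I_j$ the
function $FF^\dagger$ is a constant $P_j$, and
\begin{equation}\label{eq:P}
P_0=1,\quad P_{j-1}=C_jC_j^\dagger,\quad
P_j=C_je^{2Z_j}C_j^\dagger,\quad P_n=e^{2Z_\infty}.
\end{equation}
Moreover $\|F^{\pm1}\|\le\exp\sum_{j=1}^n\|Z_j\|$ on $\HH$.
\end{lemma}

\begin{proof}
In the coordinate $w=z-x_j$ or $w=1/z$, the coefficient of the
equation is $R/w+\sum b_mw^m$ with $R$ skew-adjoint. The function
$w^R\sum h_mw^m$ is a solution if
$$(m+\ad R)h_m=\sum_{r<m}h_rb_{m-1-r}.$$
Since $\ad R$ generates isometries, $\|(m+\ad R)^{-1}\|\le 1/m$ for
$m\ge1$, and the bound $2/m$ holds on a complex neighborhood of $R$.
Hence the series with $h_0=1$ converges near $w=0$, uniformly on a
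complex neighborhood of $Z$. This gives the first two claims.

On $I_j$ the coefficient is skew-adjoint, so $FF^\dagger$ is constant.
Letting $z$ tend to the end points gives \eqref{eq:P}, which implies
the stated bound on each $I_j$. It extends to $\HH$ by the maximum
principle, since $F^{\pm1}$ is bounded.
\end{proof}

By uniqueness, $F$, $C_j$ and $P_j$ commute with unital
$*$-homomorphisms, in particular with unitary conjugation. The $C_j$
do not change under a common translation of the poles.

\subsection{The inverse problem}
We will use the spectral factorization theorem \cite{De,RR}. Let $W$
be a weakly measurable function on the circle, with values in the
positive invertible operators on a separable Hilbert space, such that
$W^{\pm1}$ is bounded. Then there is a holomorphic function $F_0$ on
the disc, with $F_0^{\pm1}$ bounded, such that $F_0F_0^\dagger=W$
almost everywhere on the circle.

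\begin{theorem}\label{th:RH}
The map $\Pi:Z\mapsto(P_1,\ldots,P_n)$ is a real-analytic
diffeomorphism from $\A_\sa^n$ onto the set of $n$-tuples of positive
invertible elements.
\end{theorem}

\begin{proof}
Suppose $\Pi(Z)=\Pi(\tilde Z)$, with solutions $F,\tilde F$. Then
$u=F^{-1}\tilde F$ is unitary on every $I_j$, and $u^{\pm1}$ is
bounded. By Schwarz reflection and Liouville's theorem $u$ is
constant. Hence $\tilde R_j=u^{-1}R_ju$, and the normalization at
$\infty$ gives $u=1$. Thus $\Pi$ is injective.

Now let $P_1,\ldots,P_n$ be given, and put $P_0=1$. Represent the
$C^*$-algebra $\A_0$ that they generate faithfully on a separable
Hilbert space $\mathcal H$. Identify the upper half plane with the
disc, taking $i$ to the origin. Let $W=P_j$ on $I_j$, and let $F_0$ be
a spectral factor, normalized by $F_0(i)>0$.

We first show that $F_0$ takes values in $\A_0$. Let $T_j$ be the
Toeplitz operator on the Hardy space $H^2$ whose symbol is the
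indicator function of $I_j$. The Toeplitz operator on
$H^2\otimes\mathcal H$ with symbol $W^{-1}$ is
$T=\sum_jT_j\otimes P_j^{-1}$. It is an invertible element of the
spatial tensor product $\mathcal B(H^2)\otimes\A_0$, and
$T^{-1}=T_{F_0}T_{F_0}^\dagger$, where $T_{F_0}$ is multiplication by
$F_0$. Applying this to constant functions we find
\begin{equation}\label{eq:slice}
F_0(z)F_0(i)=(\phi_z\otimes\on{id})(T^{-1}),\qquad \on{Im}z>0,
\end{equation}
where $\phi_z$ is the vector functional $X\mapsto(X1)(z)$ on
$\mathcal B(H^2)$. The right hand side lies in $\A_0$ and, as an
element of $\A$, depends real-analytically on the $P_j$. Taking first
$z=i$, we see that the same is true of $F_0(z)$.

The function $P_j(F_0(\bar z)^\dagger)^{-1}$ on the lower half plane
has the same boundary values as $F_0$ almost everywhere on $I_j$. By
Morera's theorem for matrix coefficients, it continues $F_0$
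holomorphically across $I_j$. The continuation and its inverse are
bounded. It follows that $\Gamma=F_0^{-1}F_0'$ extends to a single
holomorphic function on $\C\setminus\{x_1,\ldots,x_n\}$, with
$\Gamma(\bar z)=-\Gamma(z)^\dagger$. Cauchy's estimate for the
continuations gives
$$\|\Gamma(z)\|\le \mathrm{const}\,/\min_j|z-x_j|.$$
Therefore $\Gamma=\sum_jZ_j^0/(\pi i(z-x_j))$ with $Z^0_j$
self-adjoint. Let $F$ be the solution attached to $Z^0$. Then $F_0=uF$
for a constant $u$, which is unitary since $P_0=1$. The solution
attached to $Z=uZ^0u^{-1}$ is $F_0u^{-1}$, so that $\Pi(Z)=(P_j)$.

The $Z_j^0$ are fixed linear combinations of the values of $\Gamma$ at
$n$ points of the upper half plane, and $u=F_0(i)F(i)^{-1}$. Hence
$\Pi^{-1}$ is real-analytic.
\end{proof}

\section{Linearization of products}
\label{sec:products}

We now let $\A$ be the matrix algebra containing $G$, and take
$Z\in\fp^n$, so that $R_j\in\fk$. For $y\in I_0$, the element $F(y)$ is
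the limit as $r\to+\infty$ of $r^{R_\infty}$ times the holonomy of
\eqref{eq:fuchs} from $r$ to $y$. It therefore lies in $K$. Hence $F$
and the $C_j$ take values in $G$. Define real-analytic maps
$$k_j=\kappa(C_j):\ \fp^n\to K.$$

\subsection{The isomorphism}
The following identity is proved in Appendix \ref{app:forms}.

\begin{proposition}\label{prop:forms}
On $\fp^n$ one has
\begin{equation}\label{eq:forms}
\sum_{j=1}^n\Big(d\la Z_j,k_j^{-1}dk_j\ra+(\Ad_{k_j}Z_j)^*\varpi\Big)
=Z_\infty^*\varpi.
\end{equation}
\end{proposition}

\begin{theorem}[Linearization of products]\label{th:products}
Let $M_1,\ldots,M_n$ be objects of $\Ham(\fk^*)$. The formula
$$J_x(m_1,\ldots,m_n)=(k_1(Z).m_1,\ldots,k_n(Z).m_n),\qquad
Z_j=\Phi_j(m_j),$$
defines a natural isomorphism
$J_x:(M_1\times\cdots\times M_n)^E\to M_1^E\otimes\cdots\otimes M_n^E$.
\end{theorem}

\begin{proof}
Let $L_j\in K^*$ be defined by $L_jL_j^\dagger=P_j$. By \eqref{eq:P}
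we have $C_j=L_{j-1}k_j$ and $C_je^{Z_j}K=L_jK$. Hence
\begin{equation}\label{eq:L}
E(\Ad_{k_j}Z_j)=L_{j-1}^{-1}L_j.
\end{equation}
The product of these elements is $L_n=E(Z_\infty)$, so $J_x$ preserves
the moment maps. Replacing $Z$ by $\Ad_kZ$ replaces $C_j$ by
$kC_jk^{-1}$, and $k_j$ by $k^{L_{j-1}}k_jk^{-1}$. By \eqref{eq:L},
this says that $J_x$ is equivariant.

The moment map condition shows that the pull-back of $\omega_j$ under
$m\mapsto k_j.m_j$ is $\omega_j+d\la Z_j,k_j^{-1}dk_j\ra$. By
\eqref{eq:forms}, therefore,
$J_x^*\sum\Omega_j=\sum\omega_j+Z_\infty^*\varpi$.

Consider the self-map $\psi(Z)=(\Ad_{k_j}Z_j)_j$ of $\fp^n$. By
\eqref{eq:L} the restriction of $\Pi$ to $\fp^n$ factors smoothly
through $\psi$, so $\psi$ is an injective immersion by Theorem
\ref{th:RH}. It preserves norms and is thus proper. Hence it is a
diffeomorphism, and $J_x$ is inverted by letting
$k_j(\psi^{-1}(Z))^{-1}$ act on the $j$th factor. Naturality is clear
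from the formula.
\end{proof}

\subsection{The associator}
For two factors we write $J=J_{(1,0)}$. If one of the two moment maps
is zero, then $F$ is a single power, so $J$ is the identity when one
factor is a point. For three factors put
$$J^l=(J\otimes1)\circ J_{M_1\times M_2,\,M_3},\qquad
J^r=(1\otimes J)\circ J_{M_1,\,M_2\times M_3},$$
where the subscripts on $J$ now name the two factors. Then
$$\as=(J^r)^{-1}\circ J^l$$
is a natural automorphism of $M_1\times M_2\times M_3$. It is the
associativity constraint of $\Ham(K^*)$ transported by $J$, and hence
satisfies the pentagon identity.

To compute it, consider the invariant functions
$H_{ij}=2\pi B(R_i,R_j)$ on $M_1\times\cdots\times M_n$, where
$R_j=\Phi_j/\pi i$. The Hamiltonian vector field of $H_{ij}$ is
$(R_j)_{M_i}+(R_i)_{M_j}$. It is tangent to the compact $K^n$-orbits,
and its flow $\tau_{ij}^t$ consists of automorphisms.

\begin{lemma}\label{lem:iso}
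Let $x(t)$ be a smooth path of poles, and let $\varphi_t$ be the flow
of the Hamiltonian $\sum_{i<j}H_{ij}\frac{d}{dt}\log(x_i-x_j)$. Then
$J_{x(t)}\circ\varphi_t=J_{x(0)}$.
\end{lemma}

\begin{proof}
Along the flow $m_j(t)=h_j(t).m_j(0)$, where $h_j(0)=e$ and
$$\dot h_jh_j^{-1}=-\sum_{i\ne j}R_i\,\frac{d}{dt}\log|x_i-x_j|.$$
The resulting equations for $R_j(t)=\Ad_{h_j}R_j(0)$ are the
Schlesinger equations, which express the integrability of
$dF=F\sum_jR_j\,d\log(z-x_j)$ in the variables $(z,t)$. Since
$R_\infty$ is constant and the $dt$-component is $O(1/z)$, a joint
solution which is normalized at $\infty$ for $t=0$ is so for all $t$.
The function $F(x_j+w)\,h_j\,w^{-R_j(0)}$ tends to $C_jh_j$ as
$w\to0$, and its $t$-derivative is $O(w)$ by the equation for $h_j$.
Hence $C_jh_j$ is constant, and so is $k_jh_j$.
\end{proof}

The next Lemma is proved in Appendix \ref{app:collide}.

\begin{lemma}\label{lem:collide}
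As $\eps\searrow0$, uniformly on each $K^3$-orbit,
$$J_{(1,1-\eps,0)}\circ\tau_{12}^{\log\eps}\to J^l,\qquad
J_{(1,\eps,0)}\circ\tau_{23}^{\log\eps}\to J^r.$$
\end{lemma}

\begin{theorem}[Classical Drinfeld-Kohno theorem]\label{th:assoc}
Let $\on{Hol}_\eps$ be the flow from $y=1-\eps$ to $y=\eps$ of the
$y$-dependent Hamiltonian $H_{23}/y+H_{12}/(y-1)$. Then
\begin{equation}\label{eq:KZ}
\as=\lim_{\eps\searrow0}\
\tau_{23}^{-\log\eps}\circ\on{Hol}_\eps\circ\,\tau_{12}^{\log\eps}.
\end{equation}
Thus $M\mapsto M^E$, together with $J$, is a tensor equivalence from
$\Ham(\fk^*)$ with the associator \eqref{eq:KZ} to $\Ham(K^*)$.
\end{theorem}

\begin{proof}
Lemma \ref{lem:iso} for the poles $(1,y,0)$ gives
$J_{(1,\eps,0)}\circ\on{Hol}_\eps=J_{(1,1-\eps,0)}$. Hence the map
under the limit equals
$$\big(J_{(1,\eps,0)}\circ\tau_{23}^{\log\eps}\big)^{-1}\circ
\big(J_{(1,1-\eps,0)}\circ\tau_{12}^{\log\eps}\big).$$
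All these maps, as well as $J^l$ and $J^r$, restrict to homeomorphisms
of each compact $K^3$-orbit. Uniform convergence therefore passes to
inverses and compositions, and Lemma \ref{lem:collide} applies.
\end{proof}

\section{Commutors and braidings}
\label{sec:braid}

In this Section we show that $\Ham(K^*)$ is a coboundary category, and
that it is braided only if $K$ is a torus.

\subsection{The coboundary structure}
A {\em coboundary structure} \cite{Dr,HK} consists of natural
isomorphisms $c_{M,M'}:M\otimes M'\to M'\otimes M$, trivial on the
unit object, such that $c_{M',M}\circ c_{M,M'}=1$ and
\begin{equation}\label{eq:cactus}
c_{M_2\otimes M_1,M_3}\circ(c_{M_1,M_2}\otimes1)=
c_{M_1,M_3\otimes M_2}\circ(1\otimes c_{M_2,M_3}).
\end{equation}
It gives an action of the cactus groups on multiple products
\cite{HK}. For $g\in G$ write $|g|=(gg^\dagger)^{1/2}$.

\begin{theorem}\label{th:cob}
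The maps $c=J\circ\mathrm{flip}\circ J^{-1}$ are a coboundary structure
on $\Ham(K^*)$. With $l_j=\Psi_j(m_j)$, they are given by
$$c(m_1,m_2)=\Big(\kappa\big(|l_1l_2|\,(l_1^\dagger)^{-1}|l_2|^{-1}\big).m_2,\
\ \kappa\big(|l_1l_2|\,|l_1|^{-1}\big).m_1\Big).$$
\end{theorem}

\begin{proof}
Of the axioms, only \eqref{eq:cactus} needs an argument. Let
$\rho(m_1,m_2,m_3)=(m_3,m_2,m_1)$. By naturality of $J$, the left hand
side of \eqref{eq:cactus} is $J^r\rho(J^l)^{-1}$ and the right hand
side is $J^l\rho(J^r)^{-1}$. They agree if and only if
$\rho\,\as\,\rho^{-1}=\as^{-1}$. This follows from \eqref{eq:KZ}, since
$\rho$ exchanges $H_{12}$ with $H_{23}$, which amounts to the
substitution $y\mapsto1-y$.

Let $F$ be the solution for $(Z_1,Z_2)$ with poles $(1,0)$. Then
$$\tilde F(z)=e^{Z_\infty}\big(F(1-\bar z)^\dagger\big)^{-1}$$
is the normalized solution for $(Z_2,Z_1)$. Its connection matrix at
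the pole with residue $R_j$ is
$$\tilde C_j=e^{Z_\infty}\big((C_je^{Z_j})^\dagger\big)^{-1}.$$
At the image point under $J$ we have $L_1=l_1$,
$e^{Z_\infty}=|l_1l_2|$ and $C_je^{Z_j}=L_{j-1}|l_j|k_j$, by
\eqref{eq:L}. Since $c$ acts on the factor $M_j$ by
$\kappa(\tilde C_j)k_j^{-1}$, the formula follows.
\end{proof}

For dressing orbits, regard $(l_1,l_2)$ as the triangle
$(K,\,l_1K,\,l_1l_2K)$ in $G/K$. The proof shows that $c$ replaces
$P_1$ by $e^{Z_\infty}P_1^{-1}e^{Z_\infty}$. That is, it reflects the
middle vertex in the midpoint of the opposite side.

\subsection{Non-existence of braidings}
If $K$ is a torus the two categories coincide, and the flip is a
braiding. Otherwise there are dressing orbits of positive dimension,
and we have the following result.

\begin{theorem}\label{th:nobraid}
Let $\D\subset K^*$ be a dressing orbit of positive dimension. No full
tensor subcategory of $\Ham(K^*)$ containing $\D$ admits a braiding.
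In particular, for non-abelian $K$ there is no tensor equivalence
between $\Ham(K^*)$ and $\Ham(\fk^*)$ with its usual associator, nor
between their subcategories of compact symplectic spaces.
\end{theorem}

\begin{proof}
Write $\D=E(\mathcal O)$, where $\mathcal O$ is the orbit of
$\lambda\in\fa$. Choose a root $\alpha$ with $\fg_\alpha\subset\fn$ and
$\alpha(\lambda)\ne0$, and put
$$q=e^{\alpha(\lambda)},\qquad\delta=q+q^{-1}>2.$$
By strict convexity of the norm, $n$ elements of $\mathcal O$ have sum
$n\lambda$ only if all are equal to $\lambda$. By Theorem
\ref{th:products}, the point $o_n=(e^\lambda,\ldots,e^\lambda)$ is
therefore the only point of $\D^{\otimes n}$ with moment map value
$e^{n\lambda}$. Hence it is fixed by every automorphism.

The maximal torus $T=\exp(i\fa)$ acts diagonally on $\D^{\otimes n}$
and fixes $o_n$. It preserves the symplectic form, since
$\la\theta^R,\xi\ra$ is closed for $\xi\in i\fa$. Let $V\cong\C$ be the
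real 2-plane in $T_{o_1}\D$ on which $T$ acts with weight $\alpha$. The
corresponding isotypic component of $T_{o_n}\D^{\otimes n}$ is $V^n$.
The differential of an automorphism preserves $V^n$ and commutes with
$T$, so it is complex linear on $V^n$. It also preserves the sum of
the $n$ identical area forms. Thus it is a {\em unitary} transformation
of $V^n=\C^n$.

Let $\xi=v-v^\dagger$ with $v\in\fg_\alpha$. Then
$\Ad_{e^{-\lambda}}\xi=q^{-1}v-qv^\dagger\equiv q\xi$ modulo $\fn$.
By the formula for the twisted action, the tangent space to the
$K$-orbit of $o_2$ meets $V^2$ in the line $\C(1,q)$. Automorphisms
fix this orbit pointwise. So each automorphism $f$ of $\D\otimes\D$
acts on $V^2$ by fixing $(1,q)$ and multiplying $(q,-1)$ by a number
$\zeta(f)$ of modulus one. On $V^3$, the maps $f\otimes1$ and
$1\otimes f$ act as $1+(\zeta(f)-1)e_1$ and $1+(\zeta(f)-1)e_2$, where
$e_1,e_2$ are the orthogonal projections onto the unit vectors
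$$p_1=\frac{(q,-1,0)}{\sqrt{1+q^2}},\qquad
p_2=\frac{(0,q,-1)}{\sqrt{1+q^2}}.$$
Their inner product is $-1/\delta$.

There is an automorphism $f$ with $\zeta(f)\ne1$. To see this, let
$\Phi$ be the moment map of the linearization of $\D\otimes\D$, and put
$f(m)=\exp(t\Phi(m)/i).m$. This is the Hamiltonian flow of an invariant
function. The kernel of $d\Phi$ on $V^2$ is non-zero for dimension
reasons, and $f$ acts on it by $e^{-2it\alpha(\lambda)}$, which is
different from $1$ for suitable $t$.

Now suppose $b$ is a braiding, and put $\zeta=\zeta(b_{\D,\D})$ and
$g_j=1+(\zeta-1)e_j$. The hexagon identity
$$b_{\D\otimes\D,\D}=(b_{\D,\D}\otimes1)\circ(1\otimes b_{\D,\D})$$
shows that $b_{\D\otimes\D,\D}$ acts on $V^3$ as $g_1g_2$. By
naturality it intertwines $f\otimes1$ with $1\otimes f$, so that
$g_1g_2e_1=e_2g_1g_2$. Hence the vectors
$$g_2p_1=p_1-\frac{\zeta-1}{\delta}\,p_2,\qquad
g_1^{-1}p_2=p_2-\frac{\bar\zeta-1}{\delta}\,p_1$$
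are proportional. This means $|\zeta-1|=\delta>2$, which is impossible
for $|\zeta|=1$.

The last assertion follows because a tensor equivalence would
transport the flip to a braiding.
\end{proof}

The final computation is the one governing unitarity of
Temperley-Lieb representations of braid groups \cite{Jo}. For ordinary
Hamiltonian spaces one has $\delta=2$, and the solution $\zeta=-1$ is
the flip. The braid group actions of Weinstein-Xu \cite{WX} require a
quasi-triangular structure, which in our case exists only after
complexification. The failure of associativity is also reflected in
the fact that the additive and multiplicative multiple Horn problems
have different solutions \cite{ABGL}.

\section{The Thompson conjecture for complex and real $C^*$-algebras}
\label{sec:thompson}

In this Section we deduce the Thompson conjecture from Theorem
\ref{th:RH}. Equation \eqref{eq:fuchs} is not invariant under complex
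conjugation, so the real case needs an additional step. It uses the
device, familiar from the Kashiwara-Vergne problem \cite{AM2}, of
passing to a linear equation by rescaling.

\subsection{Thompson conjecture}
We denote the unitary group of $\A$ by $\U(\A)$.

\begin{theorem}\label{th:thompson}
Let $\A$ be a unital real or complex $C^*$-algebra. There are
real-analytic maps $w_1,\ldots,w_n:\A_\sa^n\to\U(\A)$, commuting with
unital $*$-homomorphisms, with the following properties.
\begin{enumerate}
\item[(a)] The map $\nu:Z\mapsto Y$ given by
$Y_j=w_j(Z)Z_jw_j(Z)^\dagger$ is a real-analytic diffeomorphism of
$\A_\sa^n$.
\item[(b)] $(e^{Y_1}\cdots e^{Y_n})(e^{Y_1}\cdots e^{Y_n})^\dagger
=e^{2(Z_1+\cdots+Z_n)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that $\A$ is complex. Put $g_j=e^{Y_1}\cdots e^{Y_j}$ and
$g_0=1$. The map $Q(Y)=(g_jg_j^\dagger)_j$ is a real-analytic
diffeomorphism onto the tuples of positive invertible elements. Its
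inverse is given recursively by
$e^{2Y_j}=g_{j-1}^{-1}P_j(g_{j-1}^{-1})^\dagger$. Set
$$\nu=Q^{-1}\circ\Pi,\qquad w_j=g_{j-1}^{-1}C_j.$$
By \eqref{eq:P}, $w_j$ is unitary, $Y_j=w_jZ_jw_j^\dagger$, and (b)
holds. Theorem \ref{th:RH} gives (a).

We next modify $w$ so that it also commutes with anti-linear
homomorphisms. Let $S(Y)=\frac12\log(g_ng_n^\dagger)$, and put
$$S_t(Y)=t^{-1}S(tY),\qquad w^t(Z)=w(tZ),\qquad
\nu_t(Z)=t^{-1}\nu(tZ).$$
These maps and $\nu_t^{-1}$ extend analytically to $t=0$, with
$S_0(Y)=\sum Y_j$, $w^0=1$ and $\nu_0=\on{id}$. Property (b) says that
$S_t\circ\nu_t=S_0$. Define a tuple of skew-adjoint elements by
$\xi_t=\big(\dot w^t(w^t)^{-1}\big)\circ\nu_t^{-1}$, with all
operations taken componentwise. Differentiating in $t$ gives
\begin{equation}\label{eq:KV}
\dot S_t+dS_t\big([\xi_t(Y),Y]\big)=0.
\end{equation}
Let $\bar\xi_t$ be the result of the same construction in the conjugate
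algebra, that is, in $\A$ with $i$ replaced by $-i$. Since $S_t$ does
not involve $i$, and \eqref{eq:KV} is affine in $\xi_t$, the average
$\eta_t=\frac12(\xi_t+\bar\xi_t)$ also solves \eqref{eq:KV}. It
commutes with linear and with anti-linear unital $*$-homomorphisms.

We claim that $\eta_t$ is Lipschitz on bounded sets, uniformly in
$t\in[0,1]$. Since $\eta_t(Y)=t^{-1}\eta_1(tY)$, it suffices to bound
$d\eta_1$ along any bounded sequence in $\A_\sa^n$. Such a sequence is
a single point of $\ell^\infty(\A)_\sa^n$. The coordinate projections
are homomorphisms, so the norm of $d\eta_1$ at that point is the
required bound.

Now define a new family $w^t$ by
$$\dot w^t=\eta_t(\Ad_{w^t}Z)\,w^t,\qquad w^0=1.$$
Then $Z\mapsto\Ad_{w^t}Z$ is the flow of the vector field
$[\eta_t(Y),Y]$. This flow preserves norms, so by the claim it exists
on all of $[0,1]$, forwards and backwards, and consists of
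real-analytic diffeomorphisms. By \eqref{eq:KV}, $S_t(\Ad_{w^t}Z)$ is
independent of $t$. Hence $w=w^1$ satisfies (a) and (b), and commutes
with linear and anti-linear homomorphisms. A real $C^*$-algebra is the
fixed point set of the conjugation of its complexification, and the
theorem follows for it by restriction.
\end{proof}

For $n=2$ and $Y=(a/2,b/2)$ we obtain \eqref{eq:ST}. The unitaries lie
in $C^*(1,a,b)$ because the construction commutes with inclusions.

\begin{corollary}\label{cor:thompson}
Let $\Lambda_1,\ldots,\Lambda_n$ be self-adjoint elements of a unital
real or complex $C^*$-algebra $\A$. Then (a) and (b) are equivalent:
\begin{enumerate}
\item[(a)] $A_1\cdots A_n=1$ for some
$A_j\in\U(\A)\,e^{\Lambda_j}\U(\A)$;
\item[(b)] $B_1+\cdots+B_n=0$ for some $B_j$ unitarily conjugate to
$\Lambda_j$.
\end{enumerate}
\end{corollary}

\begin{proof}
Move all unitary factors in $A_1\cdots A_n$ to the right. This shows
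that (a) holds if and only if $e^{Y_1}\cdots e^{Y_n}$ is unitary for
some $Y_j$ unitarily conjugate to $\Lambda_j$. The map $\nu^{-1}$ takes
the set of such $Y$ bijectively onto the set of solutions of (b).
\end{proof}

\subsection{Anti-symplectic involutions}
We do not claim that $J_x$ commutes with the involutions considered in
\cite{AMW}, but its averaged version does. Let $\sigma$ be an
anti-holomorphic involution of $G$ preserving $K$, $K^*$ and $B$. An
anti-symplectic involution $\sigma_M$ of an object of $\Ham(\fk^*)$ is
{\em compatible} if $\Phi\circ\sigma_M=\sigma\circ\Phi$. It then
satisfies $\sigma_M(k.m)=\sigma(k).\sigma_M(m)$.

\begin{proposition}
Theorem \ref{th:products} remains true with $k_j=\kappa(g_{j-1}w_j)$,
where $w$ is the averaged map constructed above. The resulting
isomorphism commutes with every product of compatible involutions.
\end{proposition}

\begin{proof}
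On $\fp^n$ both $\xi_t$ and $\bar\xi_t$ are $\fk^n$-valued, so $w$ is
$K^n$-valued. The elements $C_j=g_{j-1}w_j$ and $P_j=g_jg_j^\dagger$
satisfy \eqref{eq:P}, and $Z\mapsto(P_j)$ is an injective immersion.
The proof of Theorem \ref{th:products} therefore applies once we know
\eqref{eq:forms}.

In the notation of Appendix \ref{app:forms}, let
$\Theta=\sum_j\varpi[g_{j-1}e^{sY_j}]-S^*\varpi$, a 2-form on $\fp^n$.
Let $\Theta_t$ be $t^{-1}$ times its pull-back under $Y\mapsto tY$, so
that $\Theta_0=0$. By Lemma \ref{lem:path}, identity \eqref{eq:forms}
is the case $t=1$ of
\begin{equation}\label{eq:formst}
\sum_jd\la Z_j,(w_j^t)^{-1}dw_j^t\ra+\nu_t^*\Theta_t=0,
\qquad \nu_t(Z)=\Ad_{w^t}Z.
\end{equation}
For the original $w$ this holds for all $t$, by Proposition
\ref{prop:forms} and rescaling. It also holds for the conjugate
construction, since replacing $i$ by $-i$ changes the sign of
$\la\cdot,\cdot\ra$ and hence of every term. The $t$-derivative of
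\eqref{eq:formst} is the pull-back under $\nu_t$ of
$$\sum_jd\la Y_j,d\xi_{t,j}\ra+\dot\Theta_t+L([\xi_t,Y])\Theta_t=0,$$
where $L$ is the Lie derivative. This equation is affine in $\xi_t$,
so $\eta_t$ satisfies it. Integrating from $t=0$ gives
\eqref{eq:formst} for the averaged map.

Finally, $\sigma$ takes the $G$-valued normalized solutions of
\eqref{eq:fuchs} to those for the conjugate complex structure. Hence it
exchanges $\xi_t$ and $\bar\xi_t$, and commutes with $w$. It also
commutes with $\kappa$, so that $k_j(\sigma Z)=\sigma(k_j(Z))$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:forms}}
\label{app:forms}

For $\fg$-valued 1-forms, $\la u\wedge v\ra$ is the 2-form
$(X,X')\mapsto\la u(X),v(X')\ra-\la u(X'),v(X)\ra$. On $G$, with
$g=lk$, let
$$\chi=\la l^{-1}dl\wedge dk\,k^{-1}\ra.$$
Consider a family of paths $\gamma_s\in G$, $0\le s\le1$. We write $d$
for the differential in the parameters and a dot for the
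$s$-derivative, and put
$$u=d\gamma\,\gamma^{-1},\qquad v=\gamma^{-1}d\gamma,\qquad
\mu=\gamma^{-1}\dot\gamma.$$
Then $\dot u=\Ad_\gamma d\mu$ and $\dot v=d\mu+[v,\mu]$, so that
$\la u\wedge\dot u\ra=\la v\wedge d\mu\ra$. Define a 2-form on the
parameter space by
$$\varpi[\gamma]=\frac12\Big(\gamma_1^*\chi-\gamma_0^*\chi
-\int_0^1\la u\wedge\dot u\ra\,ds\Big).$$
It is independent of the parametrization of the paths, and additive
under concatenation.

\begin{lemma}\label{lem:path}
Let $l$ and $k$ be functions of the parameters with values in $K^*$
and $K$.
\begin{enumerate}
\item[(a)] $\varpi[l\gamma]=\varpi[\gamma]$, and $\varpi[\gamma]=0$ for
paths in $K$.
\item[(b)] $\varpi[\gamma k]=\varpi[\gamma]
+d\int_0^1\la dk\,k^{-1},\mu\ra\,ds$.
\item[(c)] $\varpi[e^{sZ}]=\varpi$ on $\fp$.
\end{enumerate}
Consequently, for $\fp$-valued $Z$,
\begin{equation}\label{eq:side}
\varpi[lke^{sZ}]=(\Ad_kZ)^*\varpi+d\la Z,k^{-1}dk\ra.
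\end{equation}
\end{lemma}

\begin{proof}
(a) Multiplication by $l$ adds $\la l^{-1}dl\wedge u\ra$ to
$\gamma_s^*\chi$, and adds its $s$-derivative to the integrand. For
paths in $K$ all terms vanish, since $\fk$ is isotropic.

(b) Put $\vartheta=dk\,k^{-1}$. Multiplication by $k$ adds
$-\la\vartheta\wedge v\ra$ to $\gamma_s^*\chi$. The integrand becomes
$$\la(v+\vartheta)\wedge(d\mu-[\vartheta,\mu])\ra=
\la v\wedge d\mu\ra-\la\vartheta\wedge\dot v\ra-2d\la\vartheta,\mu\ra.$$
Here we used $d\vartheta=\frac12[\vartheta,\vartheta]$ and
$\la v\wedge[\vartheta,\mu]\ra=\la\vartheta\wedge[v,\mu]\ra$.

(c) We check the three properties that determine $\varpi$. The
Maurer-Cartan equations and isotropy give
$\gamma_s^*d\chi=-\frac16\la[v,v]\wedge v\ra$. By the Jacobi identity,
the $s$-derivative of this expression is $d\la v\wedge d\mu\ra$. Hence
$\varpi[\gamma]$ is closed. The pull-back of $\varpi[e^{sZ}]$ to $\fa$
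vanishes by (a) and isotropy of $\fa$, since $\chi$ vanishes on $K^*$.

Let $X=-\xi_\fp$ be the vector field $[\xi,Z]$. For $\gamma=e^{sZ}$ we
have $\mu=Z$ and $v(X)=\Ad_{\gamma^{-1}}\xi-\xi$. Therefore
$$\iota(X)\la v\wedge dZ\ra=\la\xi,\dot u+\dot v-2dZ\ra.$$
Write $e^Z=lk$, so that $l=E(Z)$. The value of $l^{-1}dl+dk\,k^{-1}$ on
$X$ is $\Ad_{l^{-1}}\xi-\Ad_k\xi$. Using isotropy,
$$\iota(X)\gamma_1^*\chi=
\la\Ad_{l^{-1}}\xi-\Ad_k\xi,\ dk\,k^{-1}-l^{-1}dl\ra
=\la\xi,u_1+v_1-2\,dl\,l^{-1}\ra,$$
where $u_1,v_1$ are the values at $s=1$. Thus
$\iota(X)\varpi[e^{sZ}]=\la\xi,dZ-dl\,l^{-1}\ra$, which is
\eqref{eq:varpi}.

Equation \eqref{eq:side} follows on writing $ke^{sZ}=e^{s\Ad_kZ}k$.
\end{proof}

We apply this to the images under $F$ of two paths in $\HH$ from $r$
to $-r$, with parameter space $\fp^n$. The first is the semicircle of
large radius $r$. The second follows the real axis, passing above each
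$x_j$ on a semicircle of small radius $\eps$. The integrand
$\la u\wedge\dot u\ra\,ds$ is twice the imaginary part of the
holomorphic form $B^\C(u\wedge\partial_zu)\,dz$. By Cauchy's theorem
the two paths give the same 2-form.

On $I_j$ the function $F$ takes values in $L_jK$, so the straight
segments contribute nothing, by (a). On the semicircle at $x_j$,
$$F=L_{j-1}\,k_j\,\eps^{R_j}\,e^{sZ_j}f_j(x_j+\eps e^{i\pi s}).$$
The last factor is $1+O(\eps)$, together with its derivatives in $s$
and $Z$. The factor $\eps^{R_j}$ lies in $K$ and has derivative
$O(|\log\eps|)$. Hence omitting $f_j$ changes the contribution by
$O(\eps\log^2\eps)$. We may then use \eqref{eq:side} with
$k=k_j\eps^{R_j}$. The factor $\eps^{R_j}$ drops out, because it
commutes with $Z_j$ and
$$\la Z_j,\eps^{-R_j}d\eps^{R_j}\ra=\pi\log\eps\ dB(R_j,R_j)$$
is closed. So as $\eps\to0$ the contribution tends to the $j$th
summand in \eqref{eq:forms}. In the same way, the contribution of the
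large semicircle tends to $Z_\infty^*\varpi$ as $r\to\infty$. This
proves the Proposition.

\section{Proof of Lemma \ref{lem:collide}}
\label{app:collide}

We prove the second limit. The first is obtained in the same way, with
the roles of the points $0$ and $1$ exchanged. All estimates are
uniform for $Z$ in a bounded set.

Let $F$ be the solution for $(Z_1,Z_2,Z_3)$ with poles $(1,\eps,0)$.
Let $F^{\rm out}$ be the solution for $(Z_1,Z_2+Z_3)$ with poles
$(1,0)$, and $F^{\rm in}$ the solution for $(Z_2,Z_3)$ with poles
$(\eps,0)$. Denote their connection matrices by
$C_1^{\rm out},C_{23}^{\rm out}$ and $C_2^{\rm in},C_3^{\rm in}$. By
Lemma \ref{lem:frob}, the three solutions and their inverses are
bounded independently of $\eps$. If $F_1,F_2$ are two of them, with
coefficients $\Gamma_1,\Gamma_2$, then
$$(F_1F_2^{-1})'=F_1(\Gamma_1-\Gamma_2)F_2^{-1}.$$

For $|z|\ge\sqrt\eps$ the coefficients of $F$ and $F^{\rm out}$ differ
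by $O(\eps/|z|^2)$. Integrating from $\infty$, we get
$F(F^{\rm out})^{-1}=1+O(\sqrt\eps)$ at $z=1$ and at $z=i\sqrt\eps$. At
the latter point, up to $O(\sqrt\eps)$, we have
$F^{\rm out}=C_{23}^{\rm out}z^{R_2+R_3}$ and
$F^{\rm in}=z^{R_2+R_3}$. For $|z|\le\sqrt\eps$ the coefficients of $F$
and $F^{\rm in}$ differ by $O(1)$. Hence
$F(F^{\rm in})^{-1}=C_{23}^{\rm out}+O(\sqrt\eps)$ throughout this
region. Passing to the limit at the poles,
$$C_1=C_1^{\rm out}+O(\sqrt\eps),\qquad
C_j=C_{23}^{\rm out}C_j^{\rm in}+O(\sqrt\eps),\quad j=2,3.$$

Now consider the map
$J'_\eps=(1\otimes J_{(\eps,0)})\circ J_{M_1,M_2\times M_3}$. It acts
on the first factor by $\kappa(C_1^{\rm out})$. With
$k=\kappa(C_{23}^{\rm out})$, it acts on the $j$th factor, $j=2,3$, by
$$\kappa(kC_j^{\rm in}k^{-1})\,k=\kappa(C_{23}^{\rm out}C_j^{\rm in}).$$
Thus the distance between $J_{(1,\eps,0)}$ and $J'_\eps$ tends to zero,
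uniformly on each $K^3$-orbit. This remains true after composing with
$\tau_{23}^{\log\eps}$, which preserves the orbits. By Lemma
\ref{lem:iso}, $J_{(\eps,0)}\circ\tau_{23}^{\log\eps}=J$ on
$M_2\times M_3$. By naturality of $J$ it follows that
$J'_\eps\circ\tau_{23}^{\log\eps}=J^r$, which completes the proof.

\end{document}
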